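# The converse of the Andreotti–Grauert theorems fails for every 1 < q < n

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1<q<n$ we construct a connected $n$-dimensional Kähler manifold that is not $q$-convex, although every coherent sheaf on it has zero cohomology in degrees $\ge q$. We also construct smoothly bounded domains in projective spaces for which the gap between cohomological completeness and completeness is arbitrarily large. The tool is a Penrose transform for arbitrary coherent sheaves. The basic example is the twistor space of the exterior of a knotted 2-sphere in $S^4$.

## 1. Introduction

A smooth real function $f$ on a complex manifold is *$q$-convex* at a point if its Levi form $L_f$ has at most $q-1$ non-positive eigenvalues there. The manifold is *$q$-convex* if it has a smooth exhaustion that is $q$-convex outside a compact set. It is *$q$-complete* if that set can be taken empty. Both properties pass to closed complex submanifolds.

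A manifold $X$ is *cohomologically $q$-complete* if $H^p(X,\mathcal F)=0$ for all $p\ge q$ and all coherent analytic sheaves $\mathcal F$ on $X$. It is *cohomologically $q$-convex* if these groups are finite-dimensional. Andreotti and Grauert [AG] proved in 1962 that $q$-complete manifolds are cohomologically $q$-complete, and that $q$-convex manifolds are cohomologically $q$-convex. The Andreotti–Grauert problem asks whether the converses hold; see already [SV].

**Previous results.** Let $X$ be connected of dimension $n$.

- Both converses hold for $q=1$ (Serre's criterion and [N]) and for $q\ge n$ (by [GW]).
- A cohomologically $q$-complete domain with $C^2$ boundary in a Stein manifold is $q$-complete (Eastwood and Vigna Suria [EV]).
- Alaoui has published counterexamples with $q=n-1$, which are open subsets of $\mathbb C^n$ [A1]. The current version of his preprint [A2] asserts that the complement of the Veronese surface is a counterexample with $(n,q)=(5,3)$. The preprint [MA] treats the weaker hypothesis of vanishing for the structure sheaf alone. We have not verified these arguments and do not use them.
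- Ottem [O] disproved the analogous converse for line bundles in a range of degrees.

**New results.** The first theorem decides both converse statements for every pair $(n,q)$ outside the classical cases.

**Theorem A.** *Let $1<q<n$. There are connected, cohomologically $q$-complete Kähler manifolds $Y$ and $\widetilde T$ of dimension $n$ such that*

1. *$Y$ is $q$-convex but not $q$-complete;*
2. *$\widetilde T$ is not $q$-convex.*

The second theorem shows that the result of [EV] fails in projective space. It also shows that there is no constant $C$ for which cohomological $q$-completeness implies $(q+C)$-completeness.

**Theorem B.**

1. *There is a smoothly bounded domain in $\mathbb P^3$ that is cohomologically 2-complete but not 2-complete.*
2. *For each $r\ge3$ there is a smoothly bounded domain in $\mathbb P^{4r-1}$ that is cohomologically $(2r+4)$-complete but not $(4r-2)$-complete.*

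We make no claim about open subsets of $\mathbb C^n$.

**Method.** Salač [S] identifies monogenic functions on an open set $U$ of quaternionic space with $H^1$ of $\mathcal O(-3)$ on the twistor space of $U$. He does this by taking cohomology along the twistor fibres, and he deduces an automatic continuation theorem. We apply the same fibrewise transform to the Serre dual of an arbitrary coherent sheaf.

Automatic continuation then shows that the higher coherent cohomology of the twistor space depends only on *finite-rank* local systems on $U$. Morse theory sees the whole fundamental group. A group of Baumslag [B] separates the two.

The use of a topological obstruction invisible to coherent cohomology is inspired by [O]. In dimension three, the Levi form computation below goes back to LeBrun [L]. Continuation of sections of vector bundles along twistor lines is Verbitsky's holography principle [V]. The sheaf-theoretic argument is in the style of [KS].

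## 2. Standard tools

All manifolds are second countable, and $\omega$ denotes the canonical sheaf. Composition with a function $\chi$ satisfying $\chi'>0$ and $\chi''\ge0$ preserves $q$-convexity. In the following statements $\mathcal F$ is a coherent sheaf on a complex manifold $X$.

**(T1)** ([AG]; [D, Ch. IX, §4]) Let $\psi$ be an exhaustion of $X$ that is $q$-convex outside a compact subset of $X_c=\{\psi<c\}$. Then $H^p(X,\mathcal F)$ is finite-dimensional for $p\ge q$. The restriction $H^p(X,\mathcal F)\to H^p(X_c,\mathcal F)$ is bijective for $p\ge q$ and has dense image for $p=q-1$.

**(T2)** ([AG], the local concavity theorem) Suppose $L_f$ has at least $\nu+1\ge2$ negative eigenvalues at $z$. Then $z$ has arbitrarily small Stein neighbourhoods $Q$ such that, for $Q^-=Q\cap\{f<f(z)\}$, restriction gives $\mathcal O(Q)\cong\mathcal O(Q^-)$, and $H^j(Q^-,\mathcal O)=0$ for $0<j<\nu$. In particular, the local cohomology stalks $\mathcal H^j_{\{f\ge f(z)\}}(\mathcal O)_z$ vanish for $j\le\nu$.

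**(T3)** ([AG], the Mittag-Leffler lemma) Let $X$ be the union of an increasing sequence of open sets $D_j$. Suppose that, for all $j$, $H^p(D_j,\mathcal F)=0$ and $H^{p-1}(D_{j+1},\mathcal F)\to H^{p-1}(D_j,\mathcal F)$ has dense image. Then $H^p(X,\mathcal F)=0$.

**(T4)** (Serre duality for coherent sheaves [RR]) If $\dim X=n$, and both $H^p(X,\mathcal F)$ and $H^{p+1}(X,\mathcal F)$ are finite-dimensional, then
$$H^p(X,\mathcal F)^*\cong H_c^{n-p}\big(X,R\mathcal Hom_{\mathcal O}(\mathcal F,\omega)\big).$$

## 3. Twistor maps

In §§3–6, either $r=1$ or $r\ge3$, and we use the following notation.

| | $n$ | $M\subset\mathbb R^5$ | $\nu$ | $q=n-\nu$ |
|---|---|---|---|---|
| $r=1$ | $3$ | unit sphere $S^4$ | $1$ | $2$ |
| $r\ge3$ | $4r-1$ | closed unit ball | $2r-5$ | $2r+4$ |

Identify $\mathbb C^{4r}$ with $\mathbb H^r\oplus\mathbb H^r$, with scalars acting on the right. Define
$$\mu:\mathbb P^n\to\mathbb R\oplus\mathbb H=\mathbb R^5,\qquad
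\mu([u,v])=\frac{\big(|u|^2-|v|^2,\ 2\sum_i v_i\bar u_i\big)}{|u|^2+|v|^2}.$$
This map records the normalized quaternionic Gram matrix of $u$ and $v$, so its image is $M$. Pairs with a given Gram matrix form one orbit of $\mathrm{Sp}(r)$, so the fibres of $\mu$ are connected. For $r=1$, $\mu$ is the twistor fibration $\mathbb P^3\to S^4$, whose fibres are projective lines. We write $X_U=\mu^{-1}(U)$.

For $\xi=(s,w)\in\mathbb R\oplus\mathbb H$, put $A_\xi(u,v)=(su+\bar wv,\ wu-sv)$. This operator is Hermitian and trace-free, and
$$A_\xi^2=|\xi|^2,\qquad \xi\cdot\mu([z])=\langle A_\xi z,z\rangle/|z|^2 .$$
For $\xi\ne0$ its eigenvalues are therefore $\pm|\xi|$, each with complex multiplicity $2r$. The critical points of $\xi\cdot\mu$ are the eigenlines, and these lie over $\pm\xi/|\xi|$. In particular, for $r\ge3$ the map $\mu$ is a proper submersion over the open ball.

Let $\phi$ be smooth near $x\in M$ in $\mathbb R^5$, and let $\xi=\nabla\phi(x)$. Call $\phi$ *admissible at $x$* if

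- $\xi\notin\mathbb Rx$, when $r=1$;
- $\xi\neq0$ and $x\ne-\xi/|\xi|$, when $r\ge3$.

**Lemma 1.** *Let $\phi$ be admissible at $x$, and let $f=\phi\circ\mu$. At every point of $\mu^{-1}(x)$, the form $L_f-C|\partial f|^2$ has at least $\nu+1$ negative eigenvalues for large $C$.*

*Proof.* Let $\mu([z])=x$ with $|z|=1$, and identify the tangent space with $\mathbb C^{4r}/\mathbb Cz$. It suffices to find a subspace $S$ of dimension at least $\nu+1$ such that $L_f$ is negative definite on $S\cap\ker\partial f$.

Put $c=\xi\cdot x$ and $g(\zeta,\zeta')=\langle(A_\xi-c)\zeta,\zeta'\rangle$. Then $g(z,z)=0$ and
$$\xi\cdot\mu([z+t\zeta])-c=\frac{2\operatorname{Re}\big(t\,g(\zeta,z)\big)+|t|^2g(\zeta,\zeta)}{|z+t\zeta|^2}.$$
Hence $\partial f(\zeta)=g(\zeta,z)$. On $\ker\partial f$ the chain rule gives
$$L_f(\zeta)=g(\zeta,\zeta)+\sum_{i,j}\phi_{ij}(x)\,\partial\mu_i(\zeta)\,\overline{\partial\mu_j(\zeta)}.\tag{1}$$

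*Case $r\ge3$.* Admissibility gives $c>-|\xi|$. So $g$ is negative definite on the $(-|\xi|)$-eigenspace $E$ of $A_\xi$. Since $g(z,z)=0$, the space $E$ injects into the tangent space. Put
$$S=\{\zeta\in E:\ \partial(\eta\cdot\mu)(\zeta)=0\text{ for all }\eta\perp\xi\}.$$
Then $\dim S\ge2r-4=\nu+1$. All the $\partial\mu_i$ vanish on $S\cap\ker\partial f$, so $L_f=g$ is negative definite there.

*Case $r=1$.* Now $|c|<|\xi|$, so $g$ has signature $(2,2)$. It induces a form of signature $(1,1)$ on $\ker\partial f=z^{\perp_g}/\mathbb Cz$.

Let $\zeta_0\neq 0$ be tangent to the twistor line through $[z]$. Then $\partial\mu(\zeta_0)=0$ and $g(\zeta_0,\zeta_0)=0$. In a basis $(\zeta_0,\zeta_1)$ of $\ker\partial f$, the last term of (1) changes only the diagonal entry belonging to $\zeta_1$. So $L_f$ and $g$ have the same determinant, which is negative. Let $S$ be spanned by an $L_f$-negative vector in $\ker\partial f$ and a vector outside $\ker\partial f$. ∎

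A *regular domain* is a nonempty connected set $U=M\cap\{\phi<0\}\neq M$, where $\phi\in C^\infty(\mathbb R^5)$ and $0$ is a regular value of both $\phi|_M$ and $\phi|_{S^4}$. Both $\phi$ and $-\phi$ are then admissible along $M\cap\{\phi=0\}$. The set $X_U$ is a connected, smoothly bounded domain in $\mathbb P^n$.

Apply Lemma 1 to $-\phi$. By compactness, $e^{Cf}$ is $q$-convex near $\partial X_U$ for large $C$. The exhaustion $-\log(1-e^{Cf})$ shows that
$$X_U\text{ is }q\text{-convex for every regular domain }U.\tag{2}$$

## 4. The Penrose transform of a coherent sheaf

Let $U$ be a regular domain, and let $\mathcal F$ be a coherent sheaf on $X_U$. We do not assume that $\mathcal F$ extends beyond $X_U$. Define a complex of sheaves of vector spaces on $U$ by
$$\mathcal P=R\mu_*R\mathcal Hom_{\mathcal O}(\mathcal F,\omega),$$
and denote its cohomology sheaves by $\mathcal P^j$, $j\ge0$. For $r=1$, $U\subset\mathbb H\subset S^4$ and $\mathcal F=\mathcal O(-1)$, the sheaf $\mathcal P^1$ is the sheaf of monogenic functions [S].

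**Proposition 2.** *For $j<\nu$, the sheaf $\mathcal P^j$ is a local system of finite rank. A section of $\mathcal P^\nu$ over $U$ with zero germ at one point is zero.*

We first prove a continuation lemma. For $w\in U$ put
$$\rho(w)=\min\big(1,\operatorname{dist}(w,M\setminus U)\big),\qquad B(w,\rho)=\{y\in M:|y-w|<\rho\}.$$
A *test pair* $(C,x)$ consists of a point $x\in U$ and a set $C=\{y\in U:|y-w|\ge|x-w|\}$, where $w\in U$ and $0<|x-w|<\rho(w)$.

**Lemma 3.** *Let $\mathcal A$ be a sheaf of vector spaces on $U$.*

1. *If $\mathcal H^0_C(\mathcal A)_x=0$ for all test pairs, then a section over $U$ with zero germ at one point is zero.*
2. *If also $\mathcal H^1_C(\mathcal A)_x=0$ for all test pairs, then $\mathcal A$ is locally constant.*
3. *If $\mathcal A$ is locally constant, then $\mathcal H^j_C(\mathcal A)_x=0$ for all $j$ and all test pairs.*

*Proof.* Let $0<\rho<\rho(w)$, and let $\iota$ be the inclusion of $B(w,\rho)$ in $U$. In case 1, the map $\mathcal A\to\iota_*\iota^{-1}\mathcal A$ is injective at every point of the compact set $\overline{B(w,\rho)}$. In case 2 it is bijective there. Taking sections over that set shows that
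$$\varinjlim_{\rho'>\rho}\mathcal A(B(w,\rho'))\longrightarrow\mathcal A(B(w,\rho))$$
is injective, respectively bijective.

Consider the supremum of the radii up to which a section vanishes, or up to which a germ extends. It follows that $\mathcal A(B(w,\rho))\to\mathcal A_w$ is injective, respectively bijective, for every $\rho\le\rho(w)$.

In case 1, the set where a section has zero germ is therefore closed as well as open. This proves 1.

In case 2, let $\rho=\rho(w)$ and $w'\in B(w,\rho/8)$. Consider the three restriction maps along
$$B(w,\rho)\supset B(w',\rho/2)\supset B(w,\rho/4)\supset B(w',\rho/8).$$
Both composites of two consecutive maps are bijective, so all three maps are bijective. Hence $\mathcal A(B(w,\rho))\to\mathcal A_{w'}$ is bijective for all $w'$ near $w$. This proves 2.

For 3, the set $B(x,\varepsilon)\setminus C$ is nonempty and convex for small $\varepsilon$ (geodesically convex if $M=S^4$). Both it and $B(x,\varepsilon)$ are contractible, so their relative cohomology with constant coefficients vanishes. ∎

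*Proof of Proposition 2.*

*Step 1. For every test pair,*
$$\mathcal H^j_C(\mathcal P)_x=0\qquad(j\le\nu).\tag{3}$$

The function $\phi(y)=|y-w|^2$ is admissible at $x$. Put $f=\phi\circ\mu$. By Lemma 1, (T2) applies to $-e^{-\kappa f}$ for large $\kappa$. Thus $\mathcal H^j_{\mu^{-1}C}(\mathcal O)_z=0$ for $j\le\nu$ and all $z\in\mu^{-1}(x)$.

Locally $\mathcal F$ has a finite free resolution. So $\mathcal D=R\mathcal Hom(\mathcal F,\omega)$ is locally represented by a bounded complex of free $\mathcal O$-modules of finite rank in degrees $\ge0$. Therefore $\mathcal H^j_{\mu^{-1}C}(\mathcal D)_z=0$ for the same $j$ and $z$. Proper base change gives
$$(R\Gamma_C\mathcal P)_x=R\Gamma\big(\mu^{-1}(x),\ (R\Gamma_{\mu^{-1}C}\mathcal D)|_{\mu^{-1}(x)}\big),$$
and (3) follows.

*Step 2. Continuation.* We show by induction on $b\le\nu$ that the truncation $\tau^{\ge b}\mathcal P$ satisfies (3). The case $b=0$ is Step 1. The triangle $\mathcal P^b[-b]\to\tau^{\ge b}\mathcal P\to\tau^{\ge b+1}\mathcal P$ gives
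$$\mathcal H^0_C(\mathcal P^b)=\mathcal H^b_C(\tau^{\ge b}\mathcal P),\qquad
\mathcal H^1_C(\mathcal P^b)\hookrightarrow\mathcal H^{b+1}_C(\tau^{\ge b}\mathcal P).$$
If $b<\nu$, both sheaves have zero stalk at $x$. So $\mathcal P^b$ is locally constant by Lemma 3(2). Lemma 3(3) and the triangle then give (3) for $\tau^{\ge b+1}\mathcal P$. At $b=\nu$, Lemma 3(1) gives the assertion about $\mathcal P^\nu$.

*Step 3. Finite rank.* Since $\mu$ is proper, (2), (T1) and (T4) give, for every regular domain $U_1\subset U$,
$$H^i_c(U_1,\mathcal P)\cong H^{n-i}(X_{U_1},\mathcal F)^*\qquad(i\le\nu),\tag{4}$$
and these spaces are finite-dimensional.

Take for $U_1$ a small shell $\{y\in M:\varepsilon<|y-w|<2\varepsilon\}$, with $|w|<1$ if $r\ge3$. On it, each $\mathcal P^j$ with $j<\nu$ is constant, with stalk $V_j$ say. Consider the spectral sequence
$$E_2^{i,j}=H_c^i(U_1,\mathcal P^j)\Longrightarrow H_c^{i+j}(U_1,\mathcal P).\tag{5}$$
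For $j<\nu$, the term $E_2^{i,j}$ equals $V_j$ if $i=1$ or $i=\dim M$, and is zero otherwise.

We argue by induction on $j<\nu$. No nonzero differential arrives at position $(1,j)$. The finitely many differentials leaving it land in lower rows, which are finite-dimensional by induction. The limit $E_\infty^{1,j}$ is finite-dimensional by (4). Hence $\dim V_j<\infty$. ∎

**Theorem 4.** *Let $U$ be a regular domain. Suppose $H^i_c(U,\mathcal V)=0$ for all $i\le\nu$ and every complex local system $\mathcal V$ of finite rank on $U$. Then $X_U$ is cohomologically $q$-complete.*

*Proof.* Use (5) with $U_1=U$, and let $i+j\le\nu$. If $j<\nu$, then $E_2^{i,j}=0$ by Proposition 2 and the hypothesis. The remaining term is $H_c^0(U,\mathcal P^\nu)$. It vanishes by Proposition 2, because $U$ is not compact. By (4), $H^p(X_U,\mathcal F)=0$ for $p\ge n-\nu=q$. ∎

## 5. A domain whose topology is invisible to finite-rank local systems

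Baumslag's group [B] is
$$G=\langle a,t\mid bab^{-1}a^{-2}\rangle,\qquad\text{where } b=tat^{-1}.$$

**Lemma 5.** *The element $a$ does not lie in $\langle t\rangle$. It acts trivially in every finite-dimensional complex representation of $G$.*

*Proof.* The group $G$ is an HNN extension of the Baumslag–Solitar group $\langle a,b\mid bab^{-1}=a^2\rangle$, so $a\ne1$. The homomorphism $G\to\mathbb Z$ with $t\mapsto1$ and $a\mapsto0$ then shows that $a\notin\langle t\rangle$.

In a finite quotient, the conjugate elements $a$ and $b$ have the same order $m$. From $a=b^mab^{-m}=a^{2^m}$ we get $m\mid2^m-1$. If $m>1$, let $p$ be its least prime factor. The order of $2$ modulo $p$ divides both $m$ and $p-1$, so it equals $1$, which is absurd.

Thus $a$ is trivial in every finite quotient. Finitely generated linear groups are residually finite by Mal'cev's theorem, and the second assertion follows. ∎

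**Proposition 6.** *There is a regular domain $U\subset M$, with closure $W$ and frontier $\Sigma=W\setminus U$, such that:*

1. *$\Sigma$ is connected, $\pi_1(W)=G$, and the image of $\pi_1(\Sigma)$ is $\langle t\rangle$;*
2. *$U$ satisfies the hypothesis of Theorem 4.*

*Proof.* We use the standard handle construction of knots with prescribed group (compare [K]). Corners are rounded throughout.

*The ball.* In $B_0=D^2\times D^3$, use polar coordinates on $D^2$ to define
$$W_0=S^1\times[\tfrac12,1]\times D^3,\qquad\Sigma=S^1\times\{\tfrac12\}\times D^3,\qquad F_0=S^1\times\{1\}\times D^3 .$$
Let $t$ be the class of $S^1$. Attach an orientable five-dimensional 1-handle $h^1$ along the interior of $F_0$. This replaces $F_0$ by $F_1=F_0\#(S^1\times S^3)$, whose fundamental group is free on $t$ and a new generator $a$.

Represent the relator of $G$ by an embedded circle in the interior of $F_1$. Its normal bundle is trivial. Attach a 2-handle $h^2$ along it, and put
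$$B=B_0\cup h^1\cup h^2,\qquad W=W_0\cup h^1\cup h^2 .$$

In $\partial(B_0\cup h^1)=S^1\times S^3$ the loop $t$ is trivial, so the attaching circle is homotopic to $a^{-1}$. Homotopic embedded circles in a 4-manifold are isotopic. Hence $h^2$ cancels $h^1$, and we may identify $B$ diffeomorphically with the closed unit ball.

The hypersurface $\Sigma$ separates $B$ and is transverse to $\partial B$. So $U=W\setminus\Sigma$ is a regular domain. The pair $(W,\Sigma)$ is homotopy equivalent to the pair formed by the presentation complex of $G$ and its circle $t$. This proves 1.

Let $\mathcal V$ be a local system of finite rank on $U$, with fibre $V$. It extends to $W$, and $H_c^*(U,\mathcal V)=H^*(W,\Sigma;\mathcal V)$. The relative cellular cochain complex is $V\to V$, in degrees 1 and 2. Its differential sends $v$ to $\delta(bab^{-1}a^{-2})$, where $\delta$ is the crossed homomorphism on the free group with $\delta(t)=0$ and $\delta(a)=v$.

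By Lemma 5, $a$ and $b$ act trivially on $V$. Therefore
$$\delta(bab^{-1}a^{-2})=\delta(b)+v-\delta(b)-2v=-v .$$
So $H^*(W,\Sigma;\mathcal V)=0$ in all degrees. This proves 2 for $r\ge3$.

*The sphere.* For $r=1$, intersect $W$, $\Sigma$ and $U$ with $\partial B=S^4$. We have $\Sigma\cap S^4=S^1\times S^2$. Up to a collar, $W\cap S^4$ is obtained from $F_1$ by surgery on the relator, so it is connected with fundamental group $G$.

The inclusions $W\cap S^4\subset W$ and $\Sigma\cap S^4\subset\Sigma$ are thus isomorphisms on $\pi_0$ and $\pi_1$. They therefore induce isomorphisms on $H^0$ and $H^1$ with local coefficients. By the five lemma, the relative $H^0$ and $H^1$ of the new pair vanish. Since $\nu=1$, this suffices. ∎

## 6. Proof of Theorem B

**Lemma 7.** *Let $Z$ be a complex manifold of dimension $m$, with an exhaustion $\psi$ that is $(m-1)$-convex on $\{\psi\ge c\}$. Let $E\subset Z$ be compact. Let $\gamma$ be a proper ray of $Z$ contained in $\{\psi>c\}\setminus E$. Then every loop $\alpha$ in $\{\psi>c\}$ based at $\gamma(0)$ is homotopic in $Z$, with fixed base point, to a loop in $Z\setminus E$.*

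*Proof.* After a small perturbation of $\psi$ and a small increase of $c$, we may assume that $\psi$ is Morse and $c$ is a regular value.

At a critical point in $\{\psi\ge c\}$, the Levi form is positive definite on a complex 2-plane. Every real hyperplane contains a complex line of this plane. So the real Hessian cannot be negative definite on a real hyperplane, and the index is at most $2m-2$.

Choose a regular value $c'>\max(c,\max_E\psi)$. By Morse theory for $-\psi$, the set $\{\psi\ge c\}$ is obtained up to homotopy from $\{\psi\ge c'\}$ by attaching cells of dimension at least 2.

Let $\gamma_1$ be an initial segment of $\gamma$ ending in $\{\psi>c'\}$. The loop $\gamma_1^{-1}\alpha\gamma_1$ is then homotopic to a loop $\beta$ in $\{\psi\ge c'\}$. So $\alpha\simeq\gamma_1\beta\gamma_1^{-1}$, which avoids $E$. ∎

Take $U$ from Proposition 6. By Theorem 4, $X_U$ is cohomologically $q$-complete.

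The map $\pi_1(X_U)\to\pi_1(U)=G$ is onto. Indeed, $\mu$ is a fibre bundle with connected fibres over $S^4$ if $r=1$, and over the open ball if $r\ge3$. In the second case, loops in $U$ can be pushed into the open ball.

Let $E\subset X_U$ be the preimage of the complement in $W$ of an open collar of $\Sigma$. This set is compact. Suppose that $X_U$ were $(n-1)$-complete. Apply Lemma 7 with $c<\min\psi$ and a ray in $X_U\setminus E$ tending to a boundary point. It shows that $\pi_1(X_U\setminus E)\to G$ is onto.

But this map factors through the fundamental group of the collar, whose image is $\langle t\rangle\ne G$. So $X_U$ is not $(n-1)$-complete. The two rows of the table in §3 give the two parts of Theorem B. ∎

## 7. Proof of Theorem A

Now $1<q<n$ are arbitrary. We use only the fibration $\mu:\mathbb P^3\to S^4$ and the sets $U,W,\Sigma\subset S^4$ of Proposition 6.

### Step 1. An extra handle

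Thicken $W$ and attach a 1-handle inside $S^4$, along an arc in the complement. We can therefore choose $\phi\in C^\infty(S^4)$ such that:

- $U=\{\phi<0\}$, and $0$ and $1$ are regular values;
- $\{0\le\phi\le1\}$ contains exactly one critical point $x_0$, which is nondegenerate of index 1.

After composing $\phi$ with a diffeomorphism supported near $x_0$, we may assume that its Hessian $H$ at $x_0$ has eigenvalues $-1,2,2,2$ for the round metric.

Put $U'=\{\phi<1\}$. The set $\{0\le\phi<1\}$ deformation retracts onto $\Sigma\cup e$, where $e$ is an arc with both ends on $\Sigma$. Choose a smooth map $\theta:U'\to\mathbb R/\mathbb Z$ that is zero near $W$ and winds once around the circle along $e$.

Let $f=\phi\circ\mu$. We claim that $f$ is 2-convex along $\mu^{-1}(x_0)$. By $\mathrm{Sp}(2)$-equivariance it suffices to check this at the point $[1,0]$. For $v\in\mathbb H=\mathbb C^2$ we have $\mu([1,v])=(1,2v)+O(|v|^2)$. Hence $L_f(v)=H(v,v)+H(vi,vi)$. This is positive for $v\neq0$, because $H$ has positive trace on every real 2-plane.

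At the other points of $\{0\le\phi\le1\}$, Lemma 1 applies to $-\phi$. By compactness, $e^{Cf}$ is 2-convex on $\{0\le f\le1\}$ for large $C$. Therefore
$$\varphi=C-\log(e^C-e^{Cf})\ \ge0$$
is an exhaustion of $X_{U'}$. The domain $X_U$ is a sublevel set $\{\varphi<c\}$, and $\varphi$ is 2-convex outside a compact subset of it.

### Step 2. Dimension $q+1$

Put $Z=X_U\times\mathbb P^{q-2}$ and $Z'=X_{U'}\times\mathbb P^{q-2}$. The pullback of $\varphi$ exhausts $Z'$ and is $q$-convex outside a compact set $K\subset Z$.

By Grauert's theorem, the direct images on $X_U$ of a coherent sheaf on $Z$ are coherent. They vanish in degrees above $q-2$. Since $X_U$ is cohomologically 2-complete, the Leray spectral sequence shows that $Z$ is cohomologically $q$-complete.

We have $\dim Z=q+1$. The argument of §6, applied to the bundle $Z\to U$, shows that $Z$ is not $q$-complete.

### Step 3. The manifold $Y$

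Put $k=n-q-1\ge0$, and embed $\mathbb P^3\times\mathbb P^{q-2}$ in some $\mathbb P^{N-1}$. Define
$$T=\{(z,s_1,\dots,s_k)\in Z'\times(\mathbb C^N)^k:\ \text{each }s_i\text{ lies on the line }z\},\qquad\psi=\varphi+|s|^2 .$$
Then $T$ is a connected Kähler manifold of dimension $n$, and $\psi\ge0$ exhausts it. If $k=0$, then $T=Z'$.

Over $Z'\setminus K$, the function $\psi$ is $q$-convex, because it is the restriction of a $q$-convex function on $(Z'\setminus K)\times\mathbb C^{Nk}$.

Off the zero section, $s:T\to\mathbb C^{Nk}$ is an injective immersion, so $L_{|s|^2}>0$. In local fibre coordinates $w$ we have $|s|^2=|w|^2e^{h(z)}$, where $L_h$ is the Fubini–Study form. Thus
$$L_{|s|^2}\ge|s|^2L_{\log|s|^2}\ge|s|^2L_h .$$
It follows that, for some $R>0$, $\psi$ is strictly plurisubharmonic at all points with $z\in K$ and $|s|\ge R$.

Replace $\varphi$ and $c$ by their images under a convex increasing function that is the identity near $[0,\max_K\varphi]$. In this way we arrange that $c>\max_K\varphi+R^2$. Then $\psi$ is $q$-convex on $T$ outside a compact subset $K_1$ of
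$$Y=\{\psi<c\}.$$

The manifold $Y$ is connected, and the exhaustion $-\log(c-\psi)$ shows that it is $q$-convex. It is not $q$-complete, because it contains $Z=Y\cap\{s=0\}$ as a closed submanifold.

We prove by descending induction on $p\ge q$ that $H^p(Y,\cdot)$ vanishes on coherent sheaves. This holds for $p>n$. If it holds for $p+1$, then $H^p(Y,\cdot)$ is right exact on coherent sheaves.

By (T1), $V=H^p(Y,\mathcal F)$ is finite-dimensional. It is a module over the polynomial ring in the coordinates of $s$. If $V\ne0$, then for the maximal ideal $\mathfrak m$ of some point $\sigma\in\mathbb C^{Nk}$,
$$0\ne V/\mathfrak mV=H^p(Y,\mathcal F/\mathfrak m\mathcal F).$$
If $\sigma\ne0$, the sheaf $\mathcal F/\mathfrak m\mathcal F$ is supported on at most one point. If $\sigma=0$, it is a coherent sheaf on $Z$. In both cases its $H^p$ vanishes, a contradiction. This proves Theorem A(1).

### Step 4. A cohomologically $q$-complete cyclic cover

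Pull $\theta$ back to $T$. It vanishes on $\{\psi<c+\varepsilon\}$ for some $\varepsilon>0$. Let
$$\widetilde T=\{(y,u)\in T\times\mathbb R:\ \theta(y)=u\bmod\mathbb Z\}.$$
This is a connected infinite cyclic cover of $T$, so it is a Kähler manifold. It contains the copies $Y_i=Y\times\{i\}$ of $Y$, for $i\in\mathbb Z$.

Choose a smooth function $\lambda\ge0$ on $\mathbb R$ with $\lambda(0)=0$ and $\lambda(u)=|u|$ for $|u|\ge1$. Let $\chi$ be convex, increasing, and equal to the identity on $[0,c]$. Then
$$\Psi=\chi(\psi)+(c+1)\lambda(u)$$
exhausts $\widetilde T$.

The form $L_{\lambda(u)}=\lambda'(u)L_\theta+\lambda''(u)|\partial\theta|^2$ vanishes over $\{\psi<c+\varepsilon\}$. Over each compact subset of $T$ it is bounded independently of the sheet. So if $\chi'$ is large enough and grows fast enough on $[c+\varepsilon,\infty)$, then $\Psi$ is $q$-convex outside $K_1\times\mathbb Z$.

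For $j\ge-1$, put $c_j=(c+1)j+c$ and $D_j=\{\Psi<c_j\}$. Thus $D_{-1}=\emptyset$. We have $c_{|i|-1}<\Psi<c_{|i|}$ on $Y_i$, and $\Psi=c_{|i|}$ on $\partial Y_i$. Hence $Y_j$ and $Y_{-j}$ are open and closed in $D_j$ for $j\ge0$, and
$$D_j=D_j'\sqcup(Y_j\cup Y_{-j})$$
with $D'_j$ open.

The function $-\log(c_j-\Psi)$ exhausts $D'_j$. It has $D_{j-1}$ as a sublevel set, and it is $q$-convex outside a compact subset of $D_{j-1}$.

Let $\mathcal F$ be coherent on $\widetilde T$. By (T1), Step 3 and induction on $j$, we have $H^p(D_j,\mathcal F)=0$ for $p\ge q$. By (T1) again, $H^{q-1}(D_j,\mathcal F)\to H^{q-1}(D_{j-1},\mathcal F)$ has dense image. By (T3), $\widetilde T$ is cohomologically $q$-complete.

### Step 5. The cover is not $q$-convex

Suppose that $\widetilde T$ is $q$-convex. Its closed submanifold $\widetilde Z'=\{s=0\}$ has dimension $q+1$. It then has an exhaustion $\Theta$ that is $q$-convex on $\{\Theta\ge d\}$ for some $d$.

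The manifold $\widetilde Z'$ is a bundle with compact connected fibres over the cyclic cover $\widetilde U'$ of $U'$ defined by $\theta$. The retraction in Step 1 lifts to a retraction of $\widetilde U'$ onto an infinite chain. This chain consists of copies $W_i$ of $W$ and arcs $e_i$ joining $\Sigma_i=\partial W_i$ to $\Sigma_{i+1}$.

Fix $j$ so large that the preimage in $\widetilde Z'$ of $\bigcup_{i\ge j}(W_i\cup e_i)$ lies in $\{\Theta>d\}$. Collapse the two parts of the chain outside $W_j$ to their attaching points. This gives a retraction $\kappa:\widetilde U'\to W_j$ with
$$\kappa(\widetilde U'\setminus W_j)\subset\Sigma_j .$$

Apply Lemma 7 to $\widetilde Z'$ with the following data.

- $E$ is the preimage of $W_j$.
- $\gamma$ lifts a ray that starts at an interior point of $e_j$ and runs along the chain away from $W_j$.
- $\alpha$ is a loop over $W_j\cup e_j$ whose image in $\pi_1(W_j)=G$ lies outside the image of $\pi_1(\Sigma_j)$. Such a loop exists by Lemma 5 and Proposition 6.

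The lemma deforms $\alpha$ to a loop avoiding $E$. Projecting to $\widetilde U'$ and applying $\kappa$ shows that its class in $G$ does come from $\pi_1(\Sigma_j)$. This contradiction proves Theorem A(2). ∎
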